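# Weil–Petersson random surfaces and Brownian surfaces of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider hyperbolic surfaces of fixed genus $g$ with $n$ cusps, sampled from the Weil–Petersson measure. We prove that, once the cusps are truncated and distances are divided by $n^{1/4}$, they converge to the Brownian surface of genus $g$, the scaling limit of uniform quadrangulations. This was previously known in genus zero. The proof rests on a bijection that removes one ideal triangle, leaves surfaces of smaller genus, and factorizes the Weil–Petersson measure. At large scales this bijection becomes the same operation as slicing a vertex of a labeled map. As a by-product we construct the Brownian surface of every genus recursively from Brownian spheres.

## 1 Introduction

Does a large random surface remember how it was made? One can make it by gluing polygons, choosing a map of genus $g$ uniformly among those of a given size. One can also impose constant curvature and sample a hyperbolic metric with many cusps from the Weil–Petersson measure. Two-dimensional quantum gravity predicts that the choice is invisible at large scales, whatever the genus.

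Enumeration supports this prediction. The numbers of maps and the Weil–Petersson volumes have the same critical exponents in every genus [1, 19]. Budd [7] found that volumes of irreducible metric maps coincide with Weil–Petersson volumes in genus $0$ and $1$. In higher genus they differ, but their generating functions have the same shape. He asked for a bijective understanding of the relation between maps and general hyperbolic surfaces, so that methods could be carried from one to the other.

For maps the geometric side is well understood. Planar quadrangulations converge to the Brownian sphere [17, 21], and Bettinelli & Miermont [5] extended this to all orientable surfaces. For hyperbolic surfaces, Budd & Curien [8] proved convergence to the Brownian sphere in genus $0$. They encode a surface by the cut locus of a cusp, which is a tree decorated with angles. This encoding has been extended to planar surfaces with boundaries [10, 25]. In positive genus there are results on the lengths of closed geodesics [9], but to our knowledge the metric scaling limit was open.

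The obstacle is that the cut locus now has cycles, around which the angles satisfy $2g$ nonlinear closure conditions. We do not solve these conditions. We open the cycles one at a time, and let the position of a new horocycle absorb the condition that is left over.

### 1.1 Definition of the random surfaces

Let $\mathcal M_{g,n}$ be the moduli space of complete hyperbolic surfaces of genus $g$ with $n$ labeled cusps. Let $Y_{g,n}$ be sampled from its normalized Weil–Petersson measure.

The horocycles of length one around the cusps of a surface $Y$ are embedded and disjoint. We write $Y^\circ$ for the complement of the open horoballs they bound, with the restriction of the hyperbolic distance $d$. A cusp is represented by a point of its unit horocycle, and the distance between two cusps is the distance between these horocycles. The space $Y^\circ$ carries two probability measures. The *cusp measure* is uniform on the cusps. The *area measure* is the normalized area, with each horoball projected onto its boundary.

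Let $Q_{g,n}$ be a bipartite quadrangulation of genus $g$ with $n$ vertices, chosen with probability proportional to $1/|\mathrm{Aut}|$. Give it the uniform measure on vertices and multiply its graph distance by $(9/8n)^{1/4}$. By [5, Theorem 1.1] it converges in law for the Gromov–Hausdorff–Prokhorov (GHP) topology. The limit $\mathsf S_g$ is the *Brownian surface of genus $g$*. We write $\mathsf S_g(t)$ for $\mathsf S_g$ with mass multiplied by $t$ and distances by $t^{1/4}$.

We need one surgical operation. Let $X$ be a closed oriented surface, possibly disconnected, with a measure and with a geodesic metric on each component. For $j=1,2,3$ let $\gamma_j$ be a shortest path of length $\ell_j>0$ from a point $q_j$ to a point $p_j$, parametrized at unit speed. Assume that

$$d(p_j,q_j)<d(p_j,q_i)\qquad\text{for all } i\neq j. \tag{1}$$

The triangle inequality shows that these *slits* are disjoint. Cut $X$ open along them, and call $\gamma_j^+,\gamma_j^-$ the left and right sides of $\gamma_j$. Put $\ell=\max_j\ell_j$, attach a segment of length $\ell-\ell_j$ at $p_j$, and continue both $\gamma_j^\pm$ along it. Finally identify

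$$\gamma_j^+(t)\sim\gamma_{j+1}^-(t),\qquad 0\le t\le \ell,\quad j\in\mathbb Z/3\mathbb Z .$$

We denote the result by $\mathsf{Glue}(X)$, and call the three glued paths its *seams*. The function $\min_j\,(d(\cdot,p_j)-\ell_j)$ is $1$-Lipschitz and, by (1), equals $-t$ at $\gamma_j(t)$. It therefore passes to $\mathsf{Glue}(X)$ and shows that the seams are shortest paths.

### 1.2 Main results

Let $c_0$ be the first positive zero of the Bessel function $J_0$, and put $c=2\pi/\sqrt{3c_0}$.

**Theorem 1.** *For every $g\ge 0$, and with $\mu_n$ either the cusp measure or the area measure,*

$$\Big(Y_{g,n}^\circ,\ \frac{d}{c\,n^{1/4}},\ \mu_n\Big)\ \xrightarrow[n\to\infty]{}\ \mathsf S_g$$

*in law for the GHP topology.*

The case $g=0$ is essentially [8, Theorem 2], and it is the only scaling limit of hyperbolic surfaces that we use. For $g\geq1$ we show that both models obey the same recursion on the genus.

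To state it, let $F$ be a bounded continuous function of a compact measured metric space. For $g,h,h'\ge1$ define

$$I_g(F)=\int_0^1 t^{\frac{5g-4}{2}}(1-t)^{-\frac12}\ \mathbb E\Big[F\big(\mathsf{Glue}(\mathsf S_{g-1}(t)\sqcup \mathsf S_0(1-t))\big)\,\mathbf 1_{\mathcal V}\Big]\,dt,$$

$$I_{h,h'}(F)=\int_{\substack{t_1,t_2,t_3>0\\ t_1+t_2+t_3=1}} t_1^{\frac{5h-3}{2}}t_2^{\frac{5h'-3}{2}}t_3^{-\frac12}\ \mathbb E\Big[F\big(\mathsf{Glue}(\mathsf S_h(t_1)\sqcup\mathsf S_{h'}(t_2)\sqcup\mathsf S_0(t_3))\big)\Big]\,dt_1dt_2 .$$

The components are independent, and each is given a uniformly random orientation. The points $p_j,q_j$ are sampled independently from the measure of their component. In $I_{h,h'}$ the $j$th pair lies on the $j$th component. In $I_g$ the first two pairs lie on $\mathsf S_{g-1}(t)$, the third lies on the sphere, and $\mathcal V$ is the event that (1) holds.

**Theorem 2.** *There are positive constants $B_0=1,B_1,B_2,\ldots$ such that, for every $g\ge1$ and every $F$,*

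$$4\pi B_g\,\mathbb E[F(\mathsf S_g)]=B_{g-1}\,I_g(F)+\sum_{h=1}^{g-1}B_hB_{g-h}\,I_{h,g-h}(F). \tag{2}$$

Both theorems are proved in Section 4. The convergence also respects the topology. Let $\operatorname{sys}(Y)$ be the length of the shortest closed geodesic of $Y$ that remains non-contractible when the cusps are filled in.

**Corollary 3.** *For $g\ge1$, the variable $\operatorname{sys}(Y_{g,n})/(c\,n^{1/4})$ converges in law to the length of the shortest non-contractible loop of $\mathsf S_g$, which is almost surely positive.*

We make three remarks.

**Total masses.** Taking $F=1$ in (2) determines the constants $B_g$. The resulting relation is a form of the one by which Chapuy [12] linked the asymptotic number of maps to Voronoï cells of Brownian surfaces. His value $\mathbb P(\mathcal V)=1/6$ gives $B_1=1/48$ and $B_2=7/(8640\pi)$.

**Earlier methods.** Slicing vertices of one-face maps to lower the genus is due to Chapuy [11]. The use of two sources with a delay comes from [20, 12]. Deducing higher genus from planar limits by gluing along geodesics is the strategy of [5], although our pieces are different. What is new here is the exact decomposition of the Weil–Petersson measure (Proposition 6), the removal of its local constraints in the limit (Lemma 8), and a gluing argument that needs only GHP convergence as input (Proposition 5).

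**Scope.** The genus is fixed and all boundaries are cusps. We do not construct a bijection between hyperbolic surfaces and irreducible metric maps.

## 2 Gluing along slits

### 2.1 Preliminaries

The following properties of $\mathsf S_g$ hold almost surely.

- **(B1)** It is a geodesic space homeomorphic to the closed orientable surface of genus $g$, and its measure has full support [18, 3].
- **(B2)** Two independently sampled points are distinct and are joined by a unique shortest path [20, 4]. This path has measure zero, since sets of positive measure have Hausdorff dimension $4$ [16, 2].
- **(B3)** Three independently sampled points satisfy $d(x,y)\neq d(x,z)$ [12, Section 2.3].

We view both approximating models as closed surfaces with geodesic metrics. In a quadrangulation we fill each face with a hemisphere. In a hyperbolic surface $Y$ we replace each horoball of boundary length $1/2$ by a hemisphere, and call the result $\bar Y$. Going from a unit horocycle to the hemisphere and back costs $2\log 2$, which is more than going around the horocycle. So $Y^\circ$ embeds isometrically in $\bar Y$, and every point of $\bar Y$ is within a universal distance of it.

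### 2.2 Thin seams

The next lemma says that the microscopic details of a gluing do not matter.

**Lemma 4.** *Let $Z$ and $Z'$ be compact geodesic spaces obtained by attaching two fillings to the same length space $N$, along the same subset $\partial N$. Let $\mathsf T$ be a metric graph that is a union of at most three segments, called legs. Assume the following.*

1. *Both fillings, with their path metrics, have maps to $\mathsf T$ that distort distances by at most $C$. These maps agree on $\partial N$, whose image is $C$-dense.*
2. *Two points of a filling that map to the same leg, at distance $r$ along it, are at distance at least $r-C$ in the whole space.*

*Then $N$ is $O(C)$-dense in both spaces, and the two distances on $N$ differ by $O(C)$.*

*Proof.* Density follows from the first assumption. Follow a shortest path of $Z$ between two points of $N$. When it first reaches the filling, over some leg, jump to its last point over that leg, and then continue in the same way. By the second assumption, each skipped part is at least as long as the corresponding segment of the leg, up to $O(C)$. There are at most three jumps. The resulting chain of paths in $N$ and segments of legs can be followed in $Z'$ at an extra cost $O(C)$. The argument is symmetric in $Z$ and $Z'$. ∎

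### 2.3 Continuity of the gluing

GHP convergence does not refer to orientations, so we must show that it nevertheless distinguishes the two sides of a slit. We use the degree of an almost isometry, in the spirit of [14].

**Proposition 5.** *Let $X_n$ and $X$ be surfaces with three slits as in Section 1.1. Suppose that each component of $X_n$, with its points $p_j^n,q_j^n$, converges in the GHP sense to the corresponding component of $X$, and has the same genus. Suppose that each $\gamma_j$ has measure zero and is the only shortest path between its endpoints.*

*Then for large $n$ there is a bijection between the orientations of $X_n$ and those of $X$ such that, for corresponding orientations, the GHP distance between $\mathsf{Glue}(X_n)$ and $\mathsf{Glue}(X)$ tends to zero. The same holds for spaces that carry two measures.*

*Proof.* Realize the convergence inside a common compact space. By uniqueness, $\gamma_j^n\to\gamma_j$ uniformly.

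*Step 1: comparison maps.* There are continuous maps $f_n:X_n\to X$ that move points by $o(1)$. To construct them, triangulate $X_n$ finely, send vertices to nearest points of $X$ and edges to shortest paths, and fill in the triangles using the uniform local contractibility of $X$. Every loop of $X$ is uniformly close to the image of a broken geodesic of $X_n$. Hence, for large $n$, $f_n$ is surjective on the fundamental group of each component. Since the genera agree, it is an isomorphism on first homology.

*Step 2: intersection numbers.* Fix $j$, and let $D_n$ be the degree of $f_n$ on the component of $\gamma_j^n$. Let $\alpha_n$ be loops in $X_n$ that stay a fixed distance away from $p_j^n$ and $q_j^n$. We claim that, for large $n$,

$$(f_n\circ\alpha_n)\cdot\gamma_j=D_n\,(\alpha_n\cdot\gamma_j^n). \tag{3}$$

Choose smooth structures in which $\gamma_j$ is a smooth arc, and perturb $f_n$ to be transverse to this arc and to its endpoints. The left side of (3) is then the intersection number of $\alpha_n$ with the $1$-chain $\eta=f_n^{-1}(\gamma_j)$. The boundary of $\eta$ consists of points near $p_j^n$ and points near $q_j^n$, with total multiplicities $D_n$ and $-D_n$. So short paths near these two points complete $\eta-D_n\gamma_j^n$ to a cycle $\zeta$.

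The image $f_n(\zeta)$ lies in a disk around $\gamma_j$. By Step 1, $\zeta$ is therefore null-homologous. Thus $\alpha_n\cdot\zeta=0$, which is (3).

Taking loops that shadow a loop crossing $\gamma_j$ once, we find $D_n=\pm1$. We match the orientations so that all degrees equal $1$. There are finitely many orientations of $X$, and we now fix one.

*Step 3: the cut surfaces converge.* Let $\hat X_n$ and $\hat X$ be the surfaces cut open along the slits, with their path metrics. The distance from a point of $\hat X_n$ to the boundary equals the distance from its projection to the slits. Away from the boundary the projection is a local isometry. Since the boundary has bounded length, the spaces $\hat X_n$ form a precompact family.

Let $\hat X'$ be a subsequential limit, taken together with the projections and the six boundary paths. Its projection to $X$ is bijective and locally isometric over the complement of the slits, and the remaining points lie on the limiting boundary paths. This gives a natural surjection $\iota:\hat X\to\hat X'$.

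We check that $\iota$ is continuous at $\gamma_j^\pm(t)$. For $t=0$ and $t=\ell_j$ this is clear, since the two sides coincide there. Otherwise take points $z^+,z^-$ of $X$ close to $\gamma_j(t)$, on the left and on the right, and let $z_n^\pm\to z^\pm$. Form a loop $\alpha_n$ as follows. Go from $z_n^+$ to $\gamma_j^n$ by a shortest path, move along $\gamma_j^n$, and reach $z_n^-$ by a shortest path from $\gamma_j^n$. Then return by shadowing a fixed path from $z^-$ to $z^+$ that avoids the slits.

The loop $f_n\circ\alpha_n$ crosses $\gamma_j$ algebraically once, from left to right. By (3), $\alpha_n$ does the same with $\gamma_j^n$. So the shortest path from $z_n^+$ arrives on the left side, and the one from $z_n^-$ arrives on the right side. This proves continuity.

The map $\iota$ is also injective. Otherwise, for some $0<t<\ell_j$, the two sides of $\gamma_j^n(t)$ would be joined in $\hat X_n$ by a path of vanishing length. Its projection would be a small loop with intersection number $\pm1$ with $\gamma_j^n$, contradicting (3).

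So $\iota$ is a homeomorphism. In both $\hat X$ and $\hat X'$ the six boundary paths are shortest paths. Hence any two points of a component are joined by a shortest path with finitely many pieces, each running along a boundary path or having its interior off the boundary. Both $\iota$ and $\iota^{-1}$ preserve the lengths of such pieces, so $\iota$ is an isometry. The measures converge because the slits of $X$ have measure zero.

*Step 4: gluing.* The seams are shortest paths. As in Lemma 4, distances in $\mathsf{Glue}(X_n)$ and $\mathsf{Glue}(X)$ are therefore minima over chains with a bounded number of steps in the cut surface and its attached segments. These minima converge uniformly by Step 3. ∎

The laws of our marked surfaces will be invariant under reversing the orientation of any one component. By Skorokhod's representation theorem, Proposition 5 then turns convergence in law of the components into convergence in law of the glued space, with uniformly random orientations in the limit.

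## 3 Removing a triangle from a hyperbolic surface

### 3.1 Delaunay triangulations and the Weil–Petersson measure

We recall standard facts about decorated surfaces [6, 22, 23, 24]. *Decorate* some of the cusps with horocycles. An ideal arc $e$ between decorated cusps has lambda length $\lambda_e=\exp(\delta/2)$, where $\delta$ is its signed length between the horocycles.

A *triangulation* is a family of disjoint such arcs that cuts the surface into ideal triangles and *monogons*, each monogon containing one undecorated cusp. Its lambda lengths are global coordinates on the decorated Teichmüller space. If the lambda lengths of a triangle satisfy the strict triangle inequalities, its *angles* are those of the Euclidean triangle with these side lengths. A monogon is given the angle $0$ opposite its side. The triangulation is *Delaunay* if all its triangles have angles, and the two angles opposite each edge sum to less than $\pi$.

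Almost every decorated surface has exactly one Delaunay triangulation. It is dual to the *spine*, the set of points with more than one shortest geodesic to the horocycles, where distances are signed. The spine is a map with one face for each decorated cusp, one leaf for each undecorated cusp, and one cubic vertex for each triangle. We use two elementary facts.

- The monogon of an undecorated cusp $q$ contains the shortest arc from $q$ to the horocycles. If $e$ is its side, then $\log\lambda_e$ is the signed length of this arc, measured from the unit horocycle of $q$.
- The spine vertex of a triangle lies at distance $|\log\tan(\phi/2)|$ from the midpoint of the side opposite the angle $\phi$.

We now normalize the Weil–Petersson measure conveniently. Decorate all $n$ cusps, and let $s_i$ be the depth of the $i$th horocycle in its cusp. By the Ptolemy relation, $\prod_e d\log\lambda_e$ does not depend on the triangulation. Define a measure $\nu$ on $\mathcal M_{g,n}$ by writing this product as $2^{1-n}\,\nu\otimes\prod_i ds_i$. In Penner's formula the Weil–Petersson form has constant coefficients in the variables $\log\lambda_e$, and the $s_i$ act by translations. So $\nu$ is a constant multiple of the Weil–Petersson measure.

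If only $k$ cusps are decorated, complete each monogon by its inner arc. Each added arc contributes a factor $\frac12ds_i$. For a triangulation of a connected surface we thus get

$$\prod_e d\log\lambda_e=2^{1-k}\ \nu\otimes\prod_{i\ \mathrm{decorated}} ds_i . \tag{4}$$

Put $a_g(n)=\nu(\mathcal M_{g,n})/n!$, with the usual orbifold weights. Surfaces with $m$ cusps, of which $k$ are distinguished and the rest unlabeled, then have total mass $(m)_k\,a_g(m)$. Here $(m)_k=m(m-1)\cdots(m-k+1)$.

### 3.2 The bijection

Let $Y\in\mathcal M_{g,n}$ have a single decorated cusp $p$. Let $T$ be a Delaunay triangle with sides $e_1,e_2,e_3$ in counterclockwise order, such that $e_3$ is separating. Let $\phi=(\phi_1,\phi_2,\phi_3)$ be the opposite angles. Remove $T$, and close each side $e_j$ with a monogon containing a new cusp $q_j$. Call the resulting surface $X$.

**Proposition 6.** *The surface $X$ has $n+5$ cusps, and $p$ splits into three cusps $p_j$, with $e_j$ based at $p_j$. One of two cases occurs.*

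- *$X$ has three components, one for each pair $(p_j,q_j)$, and total genus $g$.*
- *$X$ has two components, the first containing the pairs $1$ and $2$, and total genus $g-1$.*

*Decorate $p_j$ so that the signed distance from the unit horocycle of $q_j$ to the horocycle at $p_j$ is $\log\sin\phi_j$. Up to null sets, $(Y,T)\mapsto(X,\phi)$ is a bijection onto the pairs of these two types such that, for each $j$:*

*(a) the Delaunay monogon of $q_j$ is based at $p_j$;*

*(b) the angle $\phi_j'$ facing this monogon from the other side satisfies $\phi_j+\phi_j'<\pi$.*

*The bijection sends $\nu$ to $\kappa\,\nu\otimes d\phi_1d\phi_2$. Here $\nu$ is the product measure on the components, with $\kappa=1$ for three components and $\kappa=\frac12$ for two.*

*Proof.* The spine of $Y$ has one face, and the operation splits one of its cubic vertices into three leaves. Such a splitting gives either one face, or three faces that each contain one new leaf. The first case is impossible because the result is disconnected. This gives the three cusps $p_j$, and Euler's formula gives the genus.

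The triangulation inherited by $X$ is still Delaunay, because the condition on $e_j$ has been weakened to $\phi_j'<\pi$. After a common shift of the horocycles we have $\lambda_{e_j}=\sin\phi_j$. So (a) holds, and (b) is the Delaunay condition on $e_j$ in $Y$.

Conversely, suppose that (a) and (b) hold. Remove the three monogons and insert the decorated ideal triangle with lambda lengths $\sin\phi_j$. This gives a complete surface with one decorated cusp and a Delaunay triangulation. The two constructions are inverse to each other.

The two triangulations have the same edges and the same lambda lengths. By (4), $\nu\otimes ds$ on the side of $Y$ equals $\kappa\,\nu\otimes ds_1ds_2ds_3$ on the side of $X$. For fixed $X$ we have $ds_j=d\log\lambda_{e_j}$. It remains to divide by the common shift and to use

$$d\log\frac{\sin\phi_1}{\sin\phi_3}\wedge d\log\frac{\sin\phi_2}{\sin\phi_3}=\sum_{i<j}\cot\phi_i\cot\phi_j\ d\phi_1\wedge d\phi_2=d\phi_1\wedge d\phi_2 . \qquad ∎$$

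Next we describe the bijection at large scales. Let $\gamma_j$ be the shortest segment in $X$ from the unit horocycle of $q_j$ to that of $p_j$.

**Lemma 7.** *Suppose that these segments satisfy (1). Then there is a correspondence between $\bar Y$ and $\mathsf{Glue}(\bar X)$ whose distortion is bounded in terms of $\phi$ alone. It is the identity outside a set of bounded area containing boundedly many cusps.*

*Proof.* Constants may depend on $\phi$. Let $w_j$ be the length of the horocycle at $p_j$, so that $\ell_j=\log(\lambda_{e_j}w_j)$. We have $\ell_j\ge2\log2$, because horoballs of boundary length $2$ have disjoint interiors.

The monogon of $q_j$ occupies a length $2/\lambda_{e_j}\le w_j/2$ of this horocycle. The triangle $T$ contributes a bounded horocyclic length, hence at most a constant times $w_1$. So the horocycle of $p$ in $Y$ has length between $\frac12\max_jw_j$ and a constant times $\max_j w_j$. The unit horocycle of $p$ is therefore at the level of the end of the longest slit, up to a constant.

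Let $N$ be $\bar X$ without the three monogons and without the unit horoballs of the $p_j$. Let $\mathsf T$ be the metric graph formed by the three seams. In $\mathsf{Glue}(\bar X)$, the filling of $N$ consists of the slit monogons, bounded caps at the $p_j$, and the attached segments. In $\bar Y$ it consists of the truncated triangle $T$, a bounded cap at $p$, and three cusp sectors of width at most $1$. These sectors take the place of the attached segments.

Ideal triangles are uniformly thin, and a slit monogon is an ideal triangle. The midpoints of the $e_j$ are at bounded distance from the center of $T$ in the one space, and from the $q_j$ in the other. So both fillings map to $\mathsf T$ with bounded distortion, compatibly on $\partial N$.

The legs of $\mathsf T$ are shortest paths in $\mathsf{Glue}(\bar X)$. In $\bar Y$ they stay within a bounded distance of the three shortest geodesics from the spine vertex of $T$ to $p$. Lemma 4 now applies. ∎

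The direction of the cyclic gluing depends on a convention for left and right, which plays no role after averaging over orientations.

### 3.3 The angles at typical cusps

We will prove the following statement by induction on the genus. The constant $\rho$ does not depend on $g$.

> **H(g).** We have $a_g(n)\sim A_g\,\rho^n n^{(5g-7)/2}$ for some $A_g>0$. The convergence in Theorem 1 holds for the cusp measure. After rescaling, the Prokhorov distance between the cusp measure and the area measure tends to $0$ in probability.

Appendix A derives H(0) from [8]. Under H(g), uniformly chosen cusps converge, jointly with the surface, to independent samples from $\mathsf S_g$.

Condition (b) is microscopic, and we must show that it does not bias the limit. For distinct cusps $p,q$, let $\phi(p,q)$ be the angle facing the monogon of $q$ when only $p$ is decorated. In genus $0$ the limiting law of one such angle is part of the local limit in [8]. Passing to the complementary inequality, as we do below, is the idea of the anti-Delaunay expansion in [10].

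**Lemma 8.** *Assume H(0), …, H(h), and mark distinct uniform cusps $p_1,q_1,p_2,q_2$ of $Y_{h,n}$. Then $\phi(p_1,q_1)$ and $\phi(p_2,q_2)$ converge in law, jointly with the rescaled marked surface. The two limiting angles are independent of each other and of the limiting marked surface. Their common law is an atomless law on $(0,\pi)$ that does not depend on $h$.*

*Proof.* Mark cusps $p,q$ and a fixed number of further cusps, among them $q'$. Let $G$ be a bounded Lipschitz function of the rescaled marked surface, possibly multiplied by the indicator that $\phi(p,q')$ lies in a given interval. Set

$$u_n(\psi)=\mathbb E\big[G\,\mathbf 1\{\phi(p,q)<\pi-\psi\}\big],\qquad 0\le\psi\le\pi .$$

Apply Proposition 6 to the triangle adjacent to the monogon of $q$, with $e_3$ the side of that monogon. The third component is a sphere with three cusps, for which (b) is automatic. The event $\phi(p,q)>\pi-\psi$ becomes $\phi_1+\phi_2<\psi$.

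Dropping (a) and (b) gives upper bounds on the probabilities of the different topologies. The total mass is $(n)_2\,a_h(n)$, which is of order $\rho^nn^{(5h-3)/2}$.

- The case of two components has mass $O(n^4a_{h-1}(n))$, hence probability $O(n^{-1/2})$.
- The case in which components $1$ and $2$ both have positive genus also has probability $O(n^{-1/2})$.
- Otherwise one of these two components is planar; if $h=0$, take the smaller one. It has more than $K$ cusps with probability $O(\sum_{m>K}m^{-3/2})=O(K^{-1/2})$.

So we may assume that one of the two components is a sphere with $m\le K$ cusps, and that the other has genus $h$ and $n+2-m$ cusps. With high probability the further marks lie in the large component and their monogons are not adjacent to $T$. Then $\phi(p,q')$ is unchanged.

The angles $\phi$ and the diameter of the small component are tight. By Lemma 7, and by Lemma 4 with $\mathsf T$ a segment, distances in $Y$ differ from those in the large component by a tight amount. Under this comparison $(p,q)$ corresponds to the marked pair of the large component. Therefore

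$$u_n(0)-u_n(\psi)=2\sum_{m=3}^{K}\rho^{2-m}\iint_{\phi_1+\phi_2<\psi}u_{n+2-m}(\phi_1)\,b_m(\phi_2)\,d\phi_1d\phi_2+\varepsilon_{n,K}(\psi). \tag{5}$$

Here $b_m(\psi)$ is $(m)_2\,a_0(m)$ times the probability that $\phi(p,q)<\pi-\psi$ in $Y_{0,m}$. The error satisfies $\lim_K\limsup_n\sup_\psi|\varepsilon_{n,K}|=0$.

The series $b=\sum_m\rho^{2-m}b_m$ converges uniformly. Let $U$ be the unique bounded solution of the Volterra equation

$$U(\psi)=1-2\iint_{\phi_1+\phi_2<\psi}U(\phi_1)\,b(\phi_2)\,d\phi_1d\phi_2 .$$

It is continuous and does not depend on $h$. Suppose that $u_n(0)\to u$, and put $\Delta(\psi)=\limsup_n|u_n(\psi)-uU(\psi)|$. By (5) and Fatou's lemma, $\Delta(\psi)\le C\int_0^\psi\Delta$. Grönwall's lemma gives $\Delta=0$, that is,

$$u_n(\psi)\to u\,U(\psi). \tag{6}$$

If $G$ does not involve $\phi(p,q')$, then $u_n(0)$ converges by H(h). So a single angle is asymptotically independent of the marked surface. Its limiting law is described by $U$, and it is an atomless law on $(0,\pi)$ because $U$ is continuous with $U(0)=1$ and $U(\pi)=0$. This in turn gives the convergence of $u_n(0)$ when $G$ does involve $\phi(p,q')$, so (6) holds in that case too.

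Finally put $\xi(q)=\mathbf 1\{\phi(p_1,q)<\pi-\psi\}-U(\psi)$. Let $F(q)$ be a bounded Lipschitz function of the rescaled surface marked at $p_1,q,p_2,q_2$. By (6),

$$\mathbb E\Big[\Big(\frac1n\sum_q\xi(q)F(q)\Big)^2\Big]=\mathbb E\big[\xi(q)\xi(q')F(q)F(q')\big]+o(1)\longrightarrow0 .$$

So the conditional mean of $\xi(q_1)F(q_1)$ given $(Y,p_1,p_2,q_2)$ tends to zero in $L^2$. We may multiply it by any bounded function of $\phi(p_2,q_2)$. The result for a single angle then finishes the proof. ∎

## 4 Recursion on the genus

The *core* of a map is what remains after repeatedly pruning its leaves. In both models we mark a uniform leaf or vertex $y$ of a one-face map, and split the vertex at which the path from $y$ meets the core.

### 4.1 Hyperbolic surfaces

**Proposition 9.** *Let $g\ge1$ and assume H(0), …, H(g−1). With $Y_{g,n}$ rescaled as in Theorem 1 and carrying the cusp measure,*

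$$\frac{a_g(n)}{\rho^n n^{(5g-7)/2}}\,\mathbb E[F(Y_{g,n})]\ \longrightarrow\ \frac{1}{4\pi A_0}\Big(\frac12A_{g-1}I_g(F)+\sum_{h=1}^{g-1}A_hA_{g-h}\,I_{h,g-h}(F)\Big). \tag{7}$$

*Moreover, after rescaling, the Prokhorov distance between the two measures tends to $0$ in probability.*

*Proof.* Decorate a cusp $p$ and mark a second cusp $y$. Let $T$ be dual to the first core vertex on the path of the spine from $y$, and let $e_3$ be the side of $T$ crossed by this path. In Proposition 6, the component of the third pair is then a sphere containing $y$. The rest of $X$ is either one component of genus $g-1$, or two components of positive genera $h$ and $g-h$.

Conversely, for any $X$ of one of these types, the edges dual to $e_1,e_2$ belong to the core of the glued surface. So each such $(X,\phi)$ satisfying (a) and (b) arises exactly once. This gives the exact identity

$$\begin{aligned}(n)_2\,a_g(n)\,\mathbb E[F]={}&\frac12\sum_{m+m_3=n+5}(m)_4\,a_{g-1}(m)\ (m_3)_3\,a_0(m_3)\ J\\&+\sum_{h=1}^{g-1}\ \sum_{m_1+m_2+m_3=n+5}(m_1)_2\,a_h(m_1)\ (m_2)_2\,a_{g-h}(m_2)\ (m_3)_3\,a_0(m_3)\ J .\end{aligned} \tag{8}$$

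In each term, $J=\int\mathbb E[F(Y)\,\mathbf 1_{\mathrm{(a),(b)}}]\,d\phi_1d\phi_2$. The expectation is over independent Weil–Petersson components of the indicated types, with uniform marks.

Fix $\phi$, and let the sizes divided by $n$ converge to positive limits. For three components, (a) is automatic and $\phi_j'=\phi(p_j,q_j)$. For two components, (a) reads

$$d(p_2,q_1)-d(p_2,q_2)>\log\frac{\sin\phi_1}{\sin\phi_2},\qquad d(p_1,q_2)-d(p_1,q_1)>\log\frac{\sin\phi_2}{\sin\phi_1}.$$

By (B3) this event converges to $\mathcal V$.

On $\mathcal V$ we still have $\phi_j'=\phi(p_j,q_j)$ with high probability. To see this, decorate $p_j$ alone and consider the spine vertex adjacent to $q_j$. By Lemma 8 and Section 3.1 it is at a tight distance from $q_j$. It is therefore closer to the horocycle at $p_j$ than to the other horocycle, and it remains a vertex of the spine when both cusps are decorated.

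By Lemma 8, condition (b) thus contributes the factor $\prod_jU(\phi_j)$, independently of the limiting marked components. By Lemma 7 we may replace $Y$ by $\mathsf{Glue}(\bar X)$. Proposition 5 applies because of (B1) and (B2). So $J$ converges to $\int\prod_jU(\phi_j)\,d\phi_1d\phi_2$ times the expectation in the integrand of $I_g(F)$ or $I_{h,g-h}(F)$.

The quantities $J$ are bounded, and all exponents in these integrands exceed $-1$. Hence the sums in (8) converge as Riemann sums. We obtain (7) with the prefactor $wA_0$ in place of $1/(4\pi A_0)$, where

$$w=\rho^5\int\prod_jU(\phi_j)\,d\phi_1d\phi_2 .$$

To compute $w$, take a sphere with a decorated cusp and three marked cusps $y_1,y_2,y_3$. These occur in counterclockwise order around their branch point in the spine with probability $\frac12$. Removing the triangle dual to this branch point gives three spheres, each with three marks. The same argument with $F=1$ yields

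$$\frac12A_0=wA_0^3\int(t_1t_2t_3)^{-1/2}\,dt_1dt_2=2\pi wA_0^3 .$$

So $wA_0^2=1/(4\pi)$, which proves (7).

Finally, in each component the two measures have the same limit. Lemma 7 and Proposition 5, applied to the pair of measures, show that the same is true after gluing. ∎

### 4.2 Quadrangulations

Let $a_g'(n)$ be the sum of $1/|\mathrm{Aut}|$ over bipartite quadrangulations of genus $g$ with $n$ vertices. By [1], and by Tutte's formula in genus $0$,

$$a'_g(n)\sim A'_g\,12^n\,n^{(5g-7)/2},\qquad A_0'=\frac{1}{12^2\cdot2\sqrt\pi}.$$

We use Miermont's bijection [20], which for one source is that of Marcus and Schaeffer [13]. Choose sources $p_1,\ldots,p_k$ and integer delays such that $|\delta_i-\delta_j|<d(p_i,p_j)$ and $\delta_i-\delta_j\equiv d(p_i,p_j) \pmod 2$ for $i\neq j$. Label each vertex $v$ by $\min_j(d(v,p_j)+\delta_j)$. A rule that depends only on the four labels around a face draws one new edge in each face.

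This is a bijection onto maps of the same genus with $k$ numbered faces, whose vertex labels change by at most one along each edge. Labels are taken up to a common shift, and the vertices of the new map are those that are not sources. The inverse joins each corner to its *successor*. This is the next corner of the same face with a smaller label, or the source of that face if there is none.

We also need standard properties of the one-face map of $Q_{g,n}$ with a uniform source. They follow from the convergence of its contour and label functions, proved in [2] and recalled for $g=0$ in [16].

- **(Q1)** Rescaled distances between vertices are asymptotically equicontinuous in the contour order.
- **(Q2)** The number of non-core edges separating two uniform vertices tends to infinity in probability.
- **(Q3)** With high probability a uniform vertex is off the core, and all branches at it but one are trees with $o(n)$ vertices. For $g\ge1$, its projection onto the core has degree two in the core.

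**Proposition 10.** *For $g\ge1$, the limit (7) holds for the rescaled $Q_{g,n}$, with $a_g,A_g,\rho$ replaced by $a_g',A_g',12$.*

*Proof.* Choose a source and a second vertex $y$, and let $v$ be the projection of $y$ onto the core of the one-face map. By (Q3) we may assume that $y\neq v$ and that $v$ has exactly two core half-edges. Together with the half-edge leading to $y$, these divide the half-edges around $v$ into three blocks, each beginning with a distinguished half-edge. Split $v$ accordingly into three vertices $q_1,q_2,q_3$.

We obtain a labeled tree with distinct marked vertices $q_3$ and $y$. We also obtain one of the following:

- a two-face map of genus $g-1$, with $q_1$ in face $1$ and $q_2$ in face $2$;
- two one-face maps of positive genera, marked at $q_1$ and $q_2$.

In both cases $q_1$ and $q_2$ are off the core, and the three vertices $q_j$ have equal labels. The operation is a bijection onto such data, since each distinguished half-edge is recovered as the one leading to the core or to $y$. The associated quadrangulations have $n+4$ vertices in total.

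Consider the effect of merging the $q_j$ on the quadrangulations. Let $\gamma_j$ be the chain of successors from the corner of $q_j$ at which the merging takes place. It is a shortest path to the source $p_j$. Merging concatenates the three contours. An edge that used to wrap past the end of contour $j$ and land on $\gamma_j$ now lands on $\gamma_{j+1}$, at the same label. If $\gamma_{j+1}$ is too short, it passes on to the next chain. This is exactly the operation $\mathsf{Glue}$.

For components with one source, equality of the labels only fixes a shift, and $q_j$ is off the core with high probability. For the component with two sources, it fixes

$$\delta_2-\delta_1=d(p_1,q_1)-d(p_2,q_2).$$

By (B3), the requirement that $q_j$ lies in face $j$ then converges to $\mathcal V$. On this event the inequality required of the delays holds.

On $\mathcal V$ the vertices $q_1,q_2$ are also off the core with high probability. Indeed, in a macroscopic neighborhood of $q_j$ the labels agree, up to a shift, with the distances to $p_j$. So the two-face map agrees there with the one-face map of $p_j$. By (Q1) and (Q3), all branches at $q_j$ but one are trees contained in this neighborhood.

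There remains the parity condition on the delays, which says that $q_1$ and $q_2$ have the same color in the bipartition. The color $\chi(v)=\pm1$ is the parity of the label in a one-face encoding. Condition on the unlabeled map and on the labels of its core. The increments along the other edges are then independent and uniform in $\{-1,0,1\}$. So

$$|\mathbb E[\chi(v)\chi(v')]|\le3^{-k}$$

when $k$ such edges separate $v$ from $v'$. By (Q2), the sum of $\chi$ over the vertices first visited in any fixed portion of the contour is $o(n)$ in probability. By (Q1), the colors of uniform vertices are then asymptotically fair, independent of each other, and independent of the limiting marked surface. The parity condition therefore contributes a factor $\frac12$.

We have obtained, up to a relative error $o(1)$, the analogue of (8) with $n+4$ in place of $n+5$ and without the integral over $\phi$. Proposition 5 and the convergence of Riemann sums give (7) with the prefactor $12^4A_0'$. This equals $1/(4\pi A_0')$. ∎

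### 4.3 Proof of Theorems 1 and 2

Put $B_g=(2A_0')^gA_g'/A_0'$. The left side of the limit in Proposition 10 converges to $A_g'\,\mathbb E[F(\mathsf S_g)]$. Multiplying by $4\pi(2A_0')^g/A_0'$ gives (2). This proves Theorem 2.

We now prove by induction that H(g) holds with

$$A_g=A_0\,(2A_0)^{-g}B_g .$$

The case $g=0$ is Appendix A. Assume the claim in all genera below $g$, and substitute these values into the right side of (7). It becomes

$$\frac{A_0\,(2A_0)^{-g}}{4\pi}\Big(B_{g-1}I_g(F)+\sum_{h=1}^{g-1}B_hB_{g-h}\,I_{h,g-h}(F)\Big).$$

By (2) this equals $A_0(2A_0)^{-g}B_g\,\mathbb E[F(\mathsf S_g)]$. Taking $F=1$ gives the asymptotics of $a_g(n)$. Dividing by this case gives

$$\mathbb E[F(Y_{g,n})]\longrightarrow\mathbb E[F(\mathsf S_g)].$$

The statement about the area measure is part of Proposition 9. This proves H(g), and with it Theorem 1. ∎

## A The case of the sphere

In genus $0$ the Weil–Petersson measure is $2^{n-3}$ times the Lebesgue measure on the angles of the $n-3$ Delaunay triangles [10, Theorem 1]. By (4) and the Jacobian computed in Proposition 6, this Lebesgue measure is $\nu$. The asymptotics of $a_0(n)$ are therefore the known ones for Weil–Petersson volumes [15, 19].

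Theorem 2 of [8] makes two statements. The rescaled $Y^\circ_{0,n}$ converges to $\mathsf S_0$ for the Gromov–Hausdorff topology. The rescaled $Y_{0,n}$, with its normalized area, converges to $\mathsf S_0$ for the Gromov–Prokhorov topology. Projecting the horoballs onto their boundaries moves a typical point by a tight distance, so it does not affect the second limit.

The first statement gives GHP tightness. In any subsequential limit, the space and the support of the measure both have the law of $\mathsf S_0$ as metric spaces. Their packing numbers are ordered and have the same laws, so they are almost surely equal. Hence the support is the whole space, and GHP convergence holds for the area measure.

It remains to compare the two measures. Decorate one cusp. By Proposition 6, with (b) dropped, the expected number of triangles with an angle below $\epsilon$ is at most

$$\frac{C\epsilon}{n\,a_0(n)}\sum_{m_1+m_2+m_3=n+5}\ \prod_j m_j^2\,a_0(m_j)\ \le\ C'\epsilon n .$$

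The spine is a binary tree, which we root at a leaf. From each inner vertex, step once to the right and then always to the left until a leaf is reached. These paths are edge-disjoint and end at distinct leaves, and each vertex lies on at most two of them. Apart from an expected number $O(n/K+\epsilon n)$, they have at most $K$ edges and cross only triangles whose angles are all at least $\epsilon$. Along such a path, the center of the first triangle is within a distance $C(K,\epsilon)$ of the final cusp.

Every triangle and every monogon has area $\pi$. All but a small part of this area lies within a bounded distance of the center of the triangle, or of the cusp of the monogon. So the two measures can be coupled with a tight displacement. This proves H(0). ∎

## B Proof of Corollary 3

By Skorokhod's theorem we may assume that the rescaled $\bar Y_{g,n}$ converge almost surely. The maps $f_n$ from Step 1 of Proposition 5 are surjective on fundamental groups. They are isomorphisms, because surface groups are Hopfian.

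A loop of length $L$ in either surface is shadowed by a broken geodesic of length at most $L+o(1)$ in the other. This holds uniformly for bounded $L$, and $f_n$ matches the two homotopy classes. So the minimal lengths of non-contractible loops converge. The limit is positive, since sufficiently small loops in a compact surface are contractible.

A shortest non-contractible loop of $\bar Y$ does not reach the hemispheres, because following the unit horocycle is shorter. Its length is therefore $\operatorname{sys}(Y)$. ∎
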